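\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\p}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\SV}{\mathrm{SV}}
\newcommand{\V}{\mathrm{V}}
\newcommand{\rd}[1]{\lfloor #1\rfloor}
\newcommand{\ru}[1]{\lceil #1\rceil}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Secant non-defectivity via collisions along elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

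\begin{document}

\begin{abstract}
Galuppi and Oneto proved that $\p^m\times\p^n$, embedded in bidegree $(c,d)$ with $c,d\ge3$, is not secant defective. We show that, once $\max\{m,n\}$ exceeds an absolute constant, one can add any number of factors, of any dimensions and degrees, and only the unbalanced defects appear. We obtain the same classification for all Segre-Veronese varieties with sufficiently many factors. In this range, this answers a question of Abo, Brambilla, Galuppi and Oneto. The main new tool is a collision of double points along a shrinking elliptic curve.
\end{abstract}

\maketitle

\section{Introduction}

A projective variety is \emph{defective} if one of its secant varieties is smaller than a count of parameters predicts. For Segre-Veronese varieties, deciding defectivity means computing the dimensions of the sets of partially symmetric tensors of given rank. Alexander and Hirschowitz \cite{AH} settled the problem for the Veronese varieties $\V_m^d$. For the embedding $\SV_{m\times n}^{c,d}$ of $\p^m\times\p^n$ in bidegree $(c,d)$, the following was conjectured in \cite{AB13} and proved in \cite{GO}.

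\begin{theorem}[Galuppi--Oneto]\label{thm:GO}
If $c,d\ge3$, then $\SV_{m\times n}^{c,d}$ is not defective.
\end{theorem}

Abo, Brambilla, Galuppi and Oneto \cite{ABGO} extended this to any number of factors of degree at least $3$. Ballico \cite{Bal24} proved non-defectivity when the factors have dimensions $n_1\ge n_2\ge\cdots$, all degrees are at least $2$, and $d_1,d_2\ge3$. Linear factors and large quadratic factors are harder, and they occur in all the known infinite defective families \cite{AB12}. Special formats have been settled, see for instance \cite{DK}. The general results \cite[Theorem 1.2]{ABGO} and \cite{TBC} leave open an interval of secant varieties around the expected generic rank.

Linear factors cause one unavoidable defect. Throughout, products are Segre products, and a factor written $\p^{b-1}$ is linearly embedded. Let $Y\subset\p^{N-1}$ be non-degenerate of dimension $n\ge2$. The product $Y\times\p^{b-1}$ is \emph{unbalanced} if $b\ge N-n+2$. It is then defective \cite{AOP,CGG08}. Indeed, for $r=N-n+1$ the cone over its $r$-th secant variety consists of $N\times b$ matrices of rank at most $r$, and these form a proper subvariety of dimension $r(n+b-1)$. In \cite{ABGO} it is asked whether every defective Segre-Veronese variety with at least five factors is unbalanced. Our main result is the following.

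\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $X$ be a Segre-Veronese variety such that either
\begin{enumerate}
\item[(a)] $X=\SV_{m\times n}^{c,d}\times W$, where $c,d\ge3$, $\max\{m,n\}\ge C$ and $W$ is an arbitrary Segre-Veronese variety, or
\item[(b)] $X$ has at least $C$ factors, of arbitrary dimensions and degrees.
\end{enumerate}
Then $X$ is defective if and only if it is unbalanced.
\end{theorem}

Part (a) extends Theorem \ref{thm:GO} to arbitrary additional factors, for all $c,d\ge3$ and all but finitely many $(m,n)$. Part (b) answers the question of \cite{ABGO} for all sufficiently large numbers of factors. We do not compute $C$, and we do not settle the question for fewer than $C$ factors.

The proof rests on two criteria. The first one treats a large linear factor. The affine chart $\A^n$ of a Segre-Veronese variety is the product of the standard charts of its factors. We allow polynomial changes of coordinates on it.

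\begin{theorem}\label{thm:elliptic}
Let $Y\subset\p^{N-1}$ be a Segre-Veronese variety of dimension $n\ge52$. For coordinates $x,y,w_2,\dots,w_{n-1}$ on its affine chart, let $\xi$ be the scheme defined by $J^2$, where
\[
J=(x^{16},y^2,w_2,\dots,w_{n-1}).
\]
Assume that $\xi$ and $\rd{2N/(3n)}$ general double points impose independent conditions on hyperplanes. Then $Y\times\p^{b-1}$ is not defective for $n/2\le b\le N-n+1$.
\end{theorem}

As in \cite{Eva,GO}, we let double points collide. Here they do so along an elliptic curve which shrinks to a point. The limit linear system is the space of sections of a tensor product of two semistable bundles on that curve. Its dimension is the expected one even when the slopes are not integers. This removes the divisibility conditions which limit the usual splitting of a linear factor.

The second criterion turns an approximate statement into an exact one. For $Y\subset\p^{N-1}$ of dimension $n$, let $\delta(Y)$ be the least $\delta\ge0$ such that $q$ general double points impose independent conditions on hyperplanes whenever $N-q(n+1)\ge\delta$.

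\begin{theorem}\label{thm:product}
Let $Y\subset\p^{N-1}$ and $Z\subset\p^{M-1}$ be irreducible non-degenerate varieties of dimensions $n\ge2$ and $1\le m\le n$. Put $D=n+m+1$. Assume that
\begin{enumerate}
\item $N\ge30(n+1)(n+\delta(Y))$, and
\item $\ru{M/D}+1$ general double points of $Z$ impose independent conditions on hyperplanes.
\end{enumerate}
Then $Y\times Z$ is not defective.
\end{theorem}

The closest earlier results of this kind are those of \cite{Bal25,BBM,Bal24}, where $Z$ is a Veronese variety.

By \cite[Theorem 1.5]{MM}, an $n$-dimensional variety in $\p^{N-1}$ with generically finite Gauss map is $r$-identifiable if $(r+1)(n+1)\le N$ and it is not $(r+1)$-defective. This gives the following consequence.

\begin{corollary}
Let $X\subset\p^{N-1}$ be as in Theorem \ref{thm:main} and not unbalanced. The generic rank with respect to $X$ is $\ru{N/(\dim X+1)}$. If $r<\rd{N/(\dim X+1)}$, then the general tensor of rank $r$ has a unique decomposition.
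\end{corollary}

\subsection*{Structure of the paper}
Section \ref{sec:basics} collects the preliminaries. Theorems \ref{thm:elliptic} and \ref{thm:product} are proved in Sections \ref{sec:elliptic} and \ref{sec:arcs}. In Section \ref{sec:main} we deduce Theorem \ref{thm:main} from two statements, about a large linear and a large quadratic factor. These are proved in Sections \ref{sec:linear} and \ref{sec:quadratic}.

\section{Basics and background}\label{sec:basics}

\subsection{Linear systems with double base points}
We work over $\C$ and regard linear systems as vector spaces. For a system $\cS$, let $\cS(2^q,1^s)$ be the subspace of sections which are singular at $q$ general points and vanish at $s$ further general points. It is \emph{regular} if these conditions are independent. A general simple point imposes one condition on any non-zero system.

Let $\LL=\LL_Y$ be the system of hyperplane sections of an $n$-dimensional non-degenerate variety $Y\subset\p^{N-1}$. By Terracini's Lemma, $Y$ is not defective if and only if $\dim\LL(2^r)=\max\{0,N-r(n+1)\}$ for all $r$. It is enough to prove the inequality $\le$ for the \emph{critical} values $r=\rd{N/(n+1)}$ and $r=\ru{N/(n+1)}$. By semicontinuity we may specialize the points.

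\begin{remark}\label{rmk:delta}
Let $\delta=\delta(Y)$. Then $\LL(2^q,1^s)$ has the expected dimension if $N-q(n+1)\ge\delta$, and also if $s\ge n+\delta$. Indeed, if $N-q(n+1)<\delta$, then $\dim\LL(2^q)\le n+\delta$.
\end{remark}

\subsection{Inductive methods}
A section $\sum_ju_jF_j$ on $Y\times\p^{a-1}$ is singular at $(y,e_j)$, where $e_j$ is a coordinate point, if and only if $F_j$ is singular at $y$ and all $F_i$ vanish at $y$. Distributing the points evenly over the $e_j$ gives the following case of the splitting method of \cite{AOP}.

\begin{lemma}\label{lem:split}
If $\LL_Y(2^{\ru{q/a}})$ is regular and $q+n\ru{q/a}\le N$, then $\LL_{Y\times\p^{a-1}}(2^q)$ is regular. In particular, $\delta(Y\times\p^{a-1})\le a(n+\delta(Y))$.
\end{lemma}

The next lemma is the stationarity argument of \AA dlandsvik \cite{Adl} and of Taveira Blomenhofer and Casarotti \cite{TBC}.

\begin{lemma}\label{lem:stat}
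Let $Y$ be a Segre-Veronese variety of dimension $n$.
\begin{enumerate}
\item $\delta(Y)\le\binom n2$.
\item Suppose that a scheme of length $\ell$ imposes independent conditions on $\LL_Y$ and that $\LL_Y(2^{t+\ell})$ is regular. Then this scheme and $t$ general double points impose independent conditions.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $T_j\subset\C^N$ be the span of $j$ general affine tangent spaces. Fix a subspace $\Lambda$ and put $a_j=\dim(\Lambda\cap T_j)$. If $a_j=a_{j+1}$, then exchanging the points one at a time shows that $\Lambda\cap T_j$ does not depend on them. The vectors lying in the general $T_j$ form a subrepresentation of the irreducible representation $\C^N$. Hence $a_{j+1}>a_j$ whenever $a_j>0$ and $T_j\ne\C^N$.

For (2), let $\Lambda$ be the span of the scheme. If $a_t>0$, then $a_{t+\ell}>\ell$, which is absurd. For (1), let $\Lambda$ be a tangent space. If $q$ general tangent spaces are dependent, then $a_{q-1}\ge1$. Further tangent spaces then add at most $n-1,n-2,\dots$ dimensions, so $N<q(n+1)+\binom n2$.
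\end{proof}

\subsection{Large sequences}
The \emph{total degree} of a Segre-Veronese variety is the sum of the degrees of its factors. A sequence of Segre-Veronese varieties $Y$ is \emph{large} if the number of factors tends to infinity, or if there is a factor of degree at least $3$ whose dimension tends to infinity. We omit the index of the sequence. Statements about it are meant for all but finitely many terms, so in proofs we may pass to subsequences. We write $n,N$ for $\dim Y,\dim\LL_Y$, and similarly $n_0,N_0$ for a variety $Y_0$.

\begin{lemma}\label{lem:growth}
A large sequence $Y$ has a subsequence of one of the following types.
\begin{enumerate}
\item[(A)] $N/n^3\to\infty$.
\item[(B)] $Y=\V^3_m\times W$, where $W$ is fixed and may be a point.
\item[(C)] $N=O(n^3)$ and $Y=Y_0\times T$, where $Y_0$ is large, $n_0=o(n)$, $T$ has total degree $1$ or $2$, and every factor of $T$ has dimension of order $n$.
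\end{enumerate}
In particular $N/n\to\infty$. Moreover, along a subsequence, either $N/n^2\to\infty$ or
\begin{equation}\label{eq:thin}
Y=Y_0\times\p^{a-1},\qquad Y_0\text{ large},\qquad n_0=o(a),\qquad N_0=O(a).
\end{equation}
\end{lemma}
\begin{proof}
We may assume $N=O(n^3)$. Suppose that the number $k$ of factors tends to infinity. List the dimensions of the factors in decreasing order, each repeated as many times as its degree, and let $u$ be the third entry. Then $N\ge2^{k-3}u^3/6$, so $ku=o(n)$. The factors of dimension greater than $u$ have total degree at most $2$, and we get (C).

Suppose that $k$ is bounded. We may write $Y=Y_0\times T$, where $n_0=o(n)$ and the factors of $T$ have dimension of order $n$. If $T$ has total degree $e$, then $N$ is at least a constant multiple of $N_0n^{\min\{e,4\}}$. So $e\le3$. If $e=3$, then $N_0$ is bounded and we get (B). Otherwise we get (C). The last assertions follow because $N_0\to\infty$ in (C).
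\end{proof}

\begin{lemma}\label{lem:rough}
Let $Y$ be a Segre-Veronese variety.
\begin{enumerate}
\item $\LL_Y(2^q)$ is regular if $Y$ has total degree at least $2q-1$, or a factor of degree at least $3$ and dimension at least $q$.
\item If $Y$ is a large sequence, or if $N/n^2\to\infty$, then $\LL_Y(2^q)$ is regular for $q\le0.9N/(n+1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) In the first case, single out one point. Consider products of linear forms in which two forms vanish at each of the other points and one form, on a factor of our choice, is arbitrary. They realize every first order jet at the chosen point. In the second case, place the points over distinct coordinate points of that factor, whose tangent spaces are independent.

(2) If $N/n^2\to\infty$, use Lemma \ref{lem:stat}(1). In the situation \eqref{eq:thin} we have $q\le0.9N_0$, $\ru{q/a}=O(1)$ and $n_0=o(N_0)$. So (1) and Lemma \ref{lem:split} apply.
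\end{proof}

\subsection{Vector bundles on an elliptic curve}\label{sec:bundles}
Let $\Gamma$ be an elliptic curve with origin $o$. We use the following standard facts, for which see \cite{Ati}. The bundles of given rank and degree form an irreducible stack, and the general one is semistable. If the slope is an integer, the general one is a sum of general line bundles of equal degree.

An \emph{elementary modification} of a bundle is the kernel of a surjection onto the structure sheaf of a point. The stack of elementary modifications is irreducible, and it maps onto the stacks of both bundles. So a general elementary modification of a general bundle is general.

\section{Non-defectivity via collisions along an elliptic curve}\label{sec:elliptic}

We start with a variant of Hirschowitz's theorem that the tensor product of two general bundles on a curve is non-special, see \cite{RT}. In our situation the two bundles are modified at the same points.

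\begin{lemma}\label{lem:hecke}
Let $\cE=\bigoplus_{\nu=0}^{n-1}\OO_\Gamma(e_\nu o)$, with $e_0>e_\nu>0$ for $\nu\ge1$. Let $r\ge b$ and $f\ge0$. Put $d=\deg\cE-r-f$ and assume that all $e_\nu\ge d/n+2$. Let $\cE'\subset\cE$ be obtained by general elementary modifications at $r+f$ general points, and let $\cB\subset\OO_\Gamma^b$ be obtained by general elementary modifications at the first $r$ of them. Then $h^0(\cE'\otimes\cB)=\max\{0,bd-nr\}$.
\end{lemma}
\begin{proof}
Take general points $p_1,\dots,p_{n-1}$ and maps $\OO(e_\nu o-p_\nu)\to\OO(e_0o)$ which do not vanish at $p_\nu$. Together with the natural inclusions, they make $\bigoplus_{\nu\ge1}\OO(e_\nu o-p_\nu)$ a subbundle of $\cE$. Thus $\cE$ specializes to the sum of this subbundle and the quotient line bundle. Translations of $\Gamma$ do not change the problem, and they move the determinant freely. So we may replace $\cE$ by a sum of \emph{general} line bundles of degrees $e_0+n-1,e_1-1,\dots,e_{n-1}-1$.

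Use some of the modifications to lower every summand to degree $\ru{d/n}$, and let the others be general. By Section \ref{sec:bundles} the result is semistable. The same argument applies to $\cB$, where we first lower each summand to degree $\ru{-r/b}\le-1$. Semistability is open, so $\cE'$ and $\cB$ are both semistable for general data.

We have $H^0(\cE'\otimes\cB)=\operatorname{Hom}(\cB^\vee,\cE')$ and $H^1(\cE'\otimes\cB)^\vee=\operatorname{Hom}(\cE',\cB^\vee)$. If the slopes of $\cB^\vee$ and $\cE'$ differ, one of these spaces vanishes and Riemann--Roch concludes. If they are equal, then $\cB^\vee$ and $\cE'\otimes\lambda$ have no common stable factor for general $\lambda\in\operatorname{Pic}^0\Gamma$, as one sees from the determinants. Then $h^0(\cE'\otimes\lambda\otimes\cB)=0$. This is enough, because $\cE\otimes\lambda$ is again a sum of line bundles of the given degrees.
\end{proof}

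A \emph{fibre} of $Y\times\p^{b-1}$ is a subvariety $\{y\}\times\p^{b-1}$.

\begin{proposition}\label{prop:block}
Let $Y$ be as in Theorem \ref{thm:elliptic} and let $n/2\le b<2n$. Let $r\ge b$, $f\ge0$ and $q=N-r-f$, and assume that $|r-qb/n|\le3$. Then the sections on $Y\times\p^{b-1}$ which vanish on $r$ general double points and $f$ general fibres form a space of the expected dimension $\max\{0,qb-rn\}$.
\end{proposition}
\begin{proof}
\emph{Numerical choices.} Let $t\ge0$ be minimal such that $d=q-tn<9n$, and put $r_1=r-tb$. We claim that $r_1\ge b$ and that there is $0\le f_1\le f$ with
\[
11n+49\le e:=d+r_1+f_1\le27n+33.
\]
In every case $d+r_1\le27n+3$. If $t>0$, then $d\ge8n$ and $r_1\ge8b-3\ge4n-3$, so $f_1=0$ works. If $t=0$, the claim holds because $d+r_1+f=N\ge\operatorname{length}\xi=32(n+1)$. Write
\[
e=e_0+\dots+e_{n-1},\qquad e_0=60,\qquad 11\le e_\nu\le27\ \text{ for }\nu\ge1.
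\]

\emph{Splitting.} Place $t$ double points over each coordinate point of $\p^{b-1}$ and impose $f-f_1$ fibres. We are left with $\bigoplus_iu_i\MM_i$, where each $\MM_i$ has the form $\LL_Y(2^t,1^{t(b-1)+f-f_1})$. Its expected dimension is $N-t(n+b)-f+f_1=e$. In particular $t\le2N/(3n)$.

For $j=0,2,3,\dots$ let $\varphi_j$ be the monomial $x^\alpha y^\beta$ with $\beta\le1$ and $2\alpha+3\beta=j$. Introduce a parameter $\tau$ and put
\[
w_0=1,\qquad w_1=y^2-\tau^2x^3-\tau^{14}.
\]
Every polynomial is uniquely a $\C[\tau]$-linear combination of products of one $\varphi_j$ and one monomial in $w_1,\dots,w_{n-1}$. Let $\pi_\tau(F)\in\C^e$ collect the coefficients of the $w_\nu\varphi_j$ with $j\le e_\nu$.

At $\tau=0$ these are distinct monomials outside $J^2$. By hypothesis, $\pi_0$ maps $\LL_Y(2^t)$ onto $\C^e$. General simple points cut out a complement of the kernel, so $\pi_0\colon\MM_i\to\C^e$ is an isomorphism. Hence for small $\tau$ each $\MM_i$ has a basis $F_{\nu j}(\tau)$, regular in $\tau$, with $\pi_\tau(F_{\nu j}(\tau))=\pi_\tau(w_\nu\varphi_j)$.

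\emph{Collision.} Let $\Gamma$ be the elliptic curve $\bar y^2=\bar x^3+1$, with $o$ at infinity. The $\varphi_j(\bar x,\bar y)$ with $j\le e_\nu$ form a basis of $H^0(\OO_\Gamma(e_\nu o))$. Put $\omega_\nu=2(60-e_\nu)$, so that $\omega_\nu\ge66$ for $\nu\ge1$. Near a general point of $\Gamma\times\A^{n-1}$, define a map to $Y$ by
\[
x=\tau^4\bar x,\qquad y=\tau^7\bar y\sqrt{1+\tau^{\omega_1-14}\bar w_1/\bar y^2},\qquad w_\nu=\tau^{\omega_\nu}\bar w_\nu\quad(\nu\ge2).
\]
Then also $w_1=\tau^{\omega_1}\bar w_1$, and the map is a local isomorphism for small $\tau\ne0$.

The terms recorded by $\pi_\tau$ pull back with order at most $121$ in $\tau$. All other terms have order at least $122$. So, after division by a power of $\tau$, the pull-back of $F_{\nu j}(\tau)$ converges to $\bar w_\nu\varphi_j(\bar x,\bar y)$, where $\bar w_0=1$. By semicontinuity, it is enough to impose the remaining $r_1$ double points and $f_1$ fibres on the system
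\[
\Big\{\sum_{\nu,i}\bar w_\nu u_iG_{\nu i}\ :\ G_{\nu i}\in H^0(\OO_\Gamma(e_\nu o))\Big\}=H^0(\cE\otimes\OO_\Gamma^b)
\]
on $\Gamma\times\A^{n-1}\times\p^{b-1}$.

View $G$ as a bilinear form in $\bar w$ and $u$. It is singular at $(p,\bar w,u)$ if and only if $G(\bar w,\cdot)$ and $G(\cdot,u)$ vanish at $p$ and $G(\bar w,u)$ vanishes twice at $p$. This says that $G$ is a section of the tensor product of the elementary modifications of $\cE$ and $\OO_\Gamma^b$ at $p$ defined by $\bar w$ and $u$. A fibre modifies $\cE$ only. Lemma \ref{lem:hecke} now gives the dimension $\max\{0,bd-nr_1\}$, and $bd-nr_1=qb-rn$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:elliptic}]
If $b=N-n+1$, the critical values are $b-1$ and $b$. It is enough to place the points over distinct coordinate points of $\p^{b-1}$.

Let $b\le N-n$, let $r$ be critical and put $q=N-r$. Then $r\ge b$, $q\ge n$ and $|qb-rn|<n+b$. If $b<2n$, Proposition \ref{prop:block} applies with $f=0$.

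If $b\ge2n$, write $\C^b=\bigoplus B_i$, where all the dimensions $b_i$ lie in $[n,2n)$ and at most one differs from $n$. Specialize $r_i$ of the points to $Y\times\p(B_i)$, where $\sum r_i=r$. The system splits into systems on the $Y\times\p(B_i)$, each with $r_i$ double points and $r-r_i$ fibres. Since $b_i\le2b/3$ and $qb/n<r+1+r/n$, we have
\[
b_i\le\rd{qb_i/n}\le\ru{qb_i/n}\le r.
\]
So Proposition \ref{prop:block} applies to both roundings of $qb_i/n$. A section which is singular at a point vanishes on the fibre through it. Hence the $i$-th system is regular if $r_i\le\rd{qb_i/n}$, and it is zero if $r_i\ge\ru{qb_i/n}$. At most one $qb_i/n$ is not an integer. We can therefore achieve the first inequality for all $i$ if $rn\le qb$, and the second for all $i$ if $rn\ge qb$.
\end{proof}

\section{Non-defectivity via collisions along arcs}\label{sec:arcs}

In this section we keep the hypotheses of Theorem \ref{thm:product}. We write $\LL=\LL_Y$, $\delta=\delta(Y)$ and $E=n+\delta$, so that $N\ge30(n+1)E$. We first treat the cases in which $Z$ is replaced by a linear space or by a cone over a rational normal curve.

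\begin{lemma}\label{lem:simplex}
Let $K_0,\dots,K_m$ be regular systems of the form $\LL(2^{p_j},1^{s_j})$, of dimensions $c_j\ge q$. Assume that $(n+1)q\ge N+nE$, and put $v=\sum c_j-qD$. Then the system $(\bigoplus u_jK_j)(2^q)$ on $Y\times\p^m$ is regular if $v\ge m(n-1)$, and it is zero if $v\le-m(n-1)$.
\end{lemma}
\begin{proof}
With $q_j$ points over the $j$-th coordinate point, we get $\bigoplus K_j(2^{q_j},1^{q-q_j})$. Put $\gamma_j=(c_j-q)/n$. Since $\ru{\gamma_j}\le q-E$, Remark \ref{rmk:delta} shows that the $j$-th summand is regular if $q_j\le\gamma_j$ and zero if $q_j\ge\gamma_j$. We have $\sum\gamma_j=q+v/n$, and rounding changes each $\gamma_j$ by at most $(n-1)/n$. So $\sum\rd{\gamma_j}\ge q$ in the first case and $\sum\ru{\gamma_j}\le q$ in the second.
\end{proof}

Let $x,w_1,\dots,w_{m-1}$ be coordinates on $\A^m$. For $2\le\ell\le n+2$ and $0\le p\le2E$, consider the system on $Y\times\A^m$
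\[
\cC_\ell^p=\LL(2^p)\oplus x\LL\oplus\dots\oplus x^{\ell-1}\LL\oplus w_1\LL\oplus\dots\oplus w_{m-1}\LL.
\]
The next proof uses the differential Horace method of \cite{AH}, as was done for $m=1$ in \cite{Bal25}.

\begin{proposition}\label{prop:cone}
Put $v=\dim\cC_\ell^p-qD$.
\begin{enumerate}
\item If $v\ge m(n-1)$, then $\cC^p_\ell(2^q)$ is regular.
\item If $p=0$ and $v\le-m(n-1)$, then $\cC^0_\ell(2^q)=0$.
\item $\cC^0_{n+2}(2^N)$ is zero, and hence regular.
\end{enumerate}
\end{proposition}
\begin{proof}
For $\ell=n+2$, part (2) follows from (3). In the other cases, by adding or removing points, we may assume that $|v|\le n(m+1)\le N/30$ and $q\le N$.

\emph{One Horace step.} Consider the sections $F=\sum_{j<\ell}x^jF_j+\sum w_\nu G_\nu$, where $\ell\ge3$ and $F_0$ is constrained to lie in a regular system $K=\LL(2^{p'},1^{s'})$ of dimension $c$. Write $c=(n+1)s+\varepsilon$ with $\delta\le\varepsilon\le E$. Then $K(2^s,1^\varepsilon)=0$ by Remark \ref{rmk:delta}.

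Place $s$ points at $(y_i,x=0,w=0)$ and $\varepsilon$ points at $(y_i',x=\tau,w=0)$. Let $F$ be singular there and depend analytically on $\tau$. Then $F_0$ is singular at the $y_i$ and $F_0(y'_i)=O(\tau^2)$, so $F_0=O(\tau^2)$. In the limit, $F_0=0$, the section $F_1$ vanishes at the $y_i$ and is singular at the $y_i'$, and each $G_\nu$ vanishes at all $s+\varepsilon$ points. Divide by $x$ and use $w_\nu/x$ as new coordinates. We obtain a system of the same shape with $\ell-1$ in place of $\ell$, with $s+\varepsilon$ fewer double points, and with the same virtual dimension $v$.

\emph{Iteration.} Let $c_j,s_j,\varepsilon_j$ be these numbers after $j$ steps, and let $q_j$ be the number of remaining points. Then $c_0=N-(n+1)p$ and $c_{j+1}=N-s_j-(n+1)\varepsilon_j$, so all $c_j\ge3N/5$. Each $G_\nu$ lies in $\LL(1^{q-q_j})$, and therefore
\begin{equation}\label{eq:count}
(n+2)q_j=c_j+(\ell-j-1)N+(m-1)(N-q)-v.
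\end{equation}
For $j\le\ell-3$ this exceeds $c_j+N-c_{j+1}=(n+2)(s_j+\varepsilon_j)$. So there are enough points for $\ell-2$ steps.

Put $c=c_{\ell-2}$ and $q'=q_{\ell-2}$. We have reached a system on $Y\times\p^m$ whose summands have dimensions $c$, $N$ and $N-q+q'$. By \eqref{eq:count},
\[
(n+1)q'\ge\tfrac34(c+N-v)\ge N+nE.
\]
Moreover $Dq'\le c+mN+N/30\le Dc$, because $(n+m)c\ge6mN/5$. So all summands have dimension at least $q'$, and Lemma \ref{lem:simplex} gives (1) and (2).

In (3), each $G_\nu$ vanishes at $N$ general points, so it is zero. What remains is $(\LL(2^\varepsilon,1^s)\oplus x\LL)(2^{q'})$ on $Y\times\A^1$, where $s=s_{\ell-3}\ge n$ and $(n+2)q'=c+N$. Without the $s$ simple points, this system has dimension $s$ by Lemma \ref{lem:simplex} with $m=1$. The map $F\mapsto F_0$ is injective on it, since $\LL(2^{q'})\subset\LL(2^{q'-E},1^E)=0$. Hence the $s$ general simple points make it zero.
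\end{proof}

Let now $x,w_1,\dots,w_{m-1}$ be local coordinates at a smooth point of $Z$, and let $\ell\ge2$. Give weight $1$ to $x$ and weight $\ell-1$ to each $w_\nu$. The terms of weight at least $\ell$ form the ideal $(x^\ell,xw_\nu,w_\nu w_\mu)$. We call the corresponding scheme $\eta$, of length $\ell+m-1$, a \emph{spiked point}. We identify $\OO_\eta\otimes\LL$ with $\cC_\ell^0$.

\begin{lemma}\label{lem:spike}
Let $\MM\subset\LL_Z$ be a subsystem such that $\MM(2^t)$ is regular. If $e_i\ge m+1$ and $e_1+\dots+e_t\le\dim\MM$, then general spiked points of lengths $e_1,\dots,e_t$ impose independent conditions on $\MM$.
\end{lemma}
\begin{proof}
We can replace the double points one at a time, working in the subsystem cut out by the other schemes. So let $t=1$. The image of $Z$ under $\MM$ has dimension $m$. Its section by $m-1$ general hyperplanes is an irreducible curve which spans their intersection. At a general point of this curve, hyperplanes vanish with orders $0,1,\dots,\dim\MM-m$. Choose the equations of the $m-1$ hyperplanes as the coordinates $w_\nu$.
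\end{proof}

\begin{lemma}\label{lem:collide}
Let $\cS\subset\LL_Z\otimes\LL$ be a subspace and let $\eta$ be a spiked point.
\begin{enumerate}
\item If $\cC^0_\ell(2^q)=0$, then $\dim\cS(2^q)\le\dim\ker(\cS\to\OO_\eta\otimes\LL)$.
\item Let $\cC$ be spanned by the lowest weight parts of some elements of $\cS$. If $\cC(2^q)$ is regular, then so is $\cS(2^q)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Move $q$ general points by $(y,x,w)\mapsto(y,\tau x,\tau^{\ell-1}w)$ and pull the sections back. Part (2) follows by semicontinuity. In (1), take an analytic family of sections which are singular at the moving points. The part of weight less than $\ell$ of its pull-back satisfies the $q$ double point conditions up to $O(\tau^\ell)$, so it is itself $O(\tau^\ell)$. Thus the coefficients of weight $j<\ell$ of the original section are $O(\tau^{\ell-j})$, and they vanish in the limit.
\end{proof}

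\begin{proof}[Proof of Theorem \ref{thm:product}]
Let $r$ be critical and put $v=MN-rD$, so that $|v|<D\le3n$. As in \cite{GO}, a first collision places the limit between two systems which are far from critical.

\emph{The first collision.} Write $N=h(n+m)+p$ with $\delta\le p<\delta+n+m$. Then $p\le2E$ and $h\ge15E$. Put $r_1=hm+p$ and $r'=r-r_1$. Since $r_1+nh=N$, Remark \ref{rmk:delta} gives $\LL(2^h,1^{r_1-h})=0$.

In local coordinates at a general point $z\in Z$, write a section as $F_0+\sum_{j=1}^mz_jF_j+\cdots$. Let $P_0$ be the origin and let $P_j$ be $\tau$ times the $j$-th unit vector. Place $h$ double points over each of $P_0,\dots,P_{m-1}$, and $p$ over $P_m$. Put $A_0=F_0$ and $A_j=F_0+\tau F_j$. Up to $O(\tau^2)$, the section $A_j$ vanishes at all $r_1$ points of $Y$ and is singular at those lying over $P_j$. So $A_j=O(\tau^2)$ for $j<m$, and in the limit
\[
F_0=\dots=F_{m-1}=0,\qquad F_m\in\LL(2^p,1^{hm}).
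\]

Let $\MM^+\subset\LL_Z$ be cut out by the coefficients of $1,z_1,\dots,z_{m-1}$, and let $\MM^-\subset\MM^+$ consist of the sections singular at $z$. Put
\[
\cS^-=\MM^-\otimes\LL,\qquad\cS^+=\cS^-+\MM^+\otimes\LL(2^p).
\]
The $hm$ simple points are general. So, as in \cite[Lemma 1.9]{CGG07},
\[
\dim\LL_{Y\times Z}(2^r)\le\max\{\dim\cS^+(2^{r'})-hm,\ \dim\cS^-(2^{r'})\}.
\]
The virtual dimensions of the two systems are
\[
v^+=v+hm\ge6nm,\qquad v^-=v-n(h-p)\le-6nm.
\]
In particular $r'>0$. It remains to show that $\cS^+(2^{r'})$ is regular and that $\cS^-(2^{r'})=0$.

\emph{The spiked points.} Let $t=\ru{(M-m)/D}$. By hypothesis (2), $\MM^-(2^t)$ is regular, so $M-m>t(m+1)$. Since $D\ge2m+1$, we can write
\[
M-m=e_1+\dots+e_t,\qquad m+1\le e_i\le D,\qquad e_t\ge m+2,\qquad e_i=D\ \text{ for }i\le t-3.
\]
Take general spiked points $\eta_i$ of length $e_i$. Let $\eta_t^-\subset\eta_t$ be the spiked point of length $e_t-1$ in the same coordinates. By Lemma \ref{lem:spike}, $\MM^+$ restricts isomorphically to $\eta_1\cup\dots\cup\eta_t$, and $\MM^-$ restricts isomorphically to $\eta_1\cup\dots\cup\eta_{t-1}\cup\eta_t^-$.

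\emph{The system $\cS^-$.} Apply Lemma \ref{lem:collide}(1) successively at $\eta_1,\dots,\eta_{t-1},\eta_t^-$. By Proposition \ref{prop:cone}, we can make the corresponding model system zero with virtual dimension $0$ for $i\le t-3$, and with virtual dimension at least $-n(m+1)\ge-2nm$ for the other $i$. Since $v^-\le-6nm$, there are enough points. Thus $\cS^-(2^{r'})=0$.

\emph{The system $\cS^+$.} Let $\ell=e_t-m+1$. Consider the sections of $\MM^\pm$ which vanish on $\eta_1,\dots,\eta_{t-1}$, and their lowest weight parts at $\eta_t$. From $\MM^-$ we get $1,x,\dots,x^{\ell-2}$ and $w_\nu+\lambda_\nu x^{\ell-1}$, for some constants $\lambda_\nu$. From $\MM^+$ we also get $x^{\ell-1}$. Take $w_\nu+\lambda_\nu x^{\ell-1}$ as the new coordinate $w_\nu$, and then apply $(x,w)\mapsto(1/x,w/x^{\ell-1})$. The corresponding lowest weight parts of $\cS^+$ become $\cC_\ell^p$, up to a common factor.

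By Proposition \ref{prop:cone}(1), there is $q_t$ such that $\cC^p_\ell(2^{q_t})$ is regular of dimension at most $2nm$. By Lemma \ref{lem:collide}(2), $q_t$ general double points are independent on the kernel of the surjection $\cS^+\to\bigoplus_{i<t}\OO_{\eta_i}\otimes\LL$. So $\cS^+(2^{q_t})$ is regular, and it still maps onto this sum. Repeat the argument at $\eta_{t-1},\dots,\eta_1$ with the models $\cC^0$, using Proposition \ref{prop:cone}(3) for $i\le t-3$. We obtain a regular system $\cS^+(2^q)$ of dimension at most $6nm\le v^+$. Hence $r'\le q$, and $\cS^+(2^{r'})$ is regular.
\end{proof}

\section{Segre-Veronese varieties with only unbalanced defects}\label{sec:main}

\begin{remark}\label{rmk:outer}
Consider a sequence of pairs $Y,Z$ of Segre-Veronese varieties with $m\le n$ and $n\to\infty$. Condition (2) of Theorem \ref{thm:product} holds if $Z$ is fixed of total degree at least $3$, by Lemma \ref{lem:rough}(1). It also holds if $Z$ is large or if $M/m^2\to\infty$. This follows from Lemma \ref{lem:rough}(2), because $D\ge\frac32(m+1)$ and $M/m\to\infty$. In particular, it holds if $Z$ is the product of a Veronese variety of degree at least $3$ and a fixed Segre-Veronese variety or a point.
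\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Unbalanced varieties are defective, as recalled in the introduction. Suppose that no constant $C$ exists. Then there is a sequence of defective varieties $X$, none of them unbalanced, either of type (a) with $\max\{m,n\}\to\infty$, or with a number $k\to\infty$ of factors.

Write $X=Y\times Z$ as follows. In the first case, $Z$ is a factor of smaller dimension among the two distinguished ones. In the second case, $Z$ is the product of the $\rd{k/3}$ factors of smallest dimension. Then $Y$ is large, $\dim Z\le\dim Y$, and condition (2) of Theorem \ref{thm:product} holds by Remark \ref{rmk:outer}. We now write $n=\dim Y$ and apply Lemma \ref{lem:growth} to $Y$. In each case we show that $X$ is not defective, which is a contradiction.

\emph{Type (A).} Condition (1) of Theorem \ref{thm:product} holds by Lemma \ref{lem:stat}(1).

\emph{Type (B).} Here $X=\V_m^3\times Z\times W$, where $m\to\infty$, $W$ is fixed, and $Z$ is a Veronese variety of degree at least $3$ and dimension at most $m$. We have $\delta(\V^3_m)=0$ for $m\ge5$ by \cite{AH}. If $\dim(Z\times W)\le m$, apply Theorem \ref{thm:product} to the pair $\V_m^3$ and $Z\times W$. Otherwise $\dim Z\ge\dim W$, and there are three possibilities.
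\begin{itemize}
\item All factors of $W$ are linear. Then $\delta(Y)=O(m)$ by Lemma \ref{lem:split}, and Theorem \ref{thm:product} applies to $Y$ and $Z$.
\item $W$ has total degree at least $3$. By Theorem \ref{thm:GO} we have $\delta(\V_m^3\times Z)=0$, and Theorem \ref{thm:product} applies to $\V_m^3\times Z$ and $W$.
\item $W$ is a single quadratic factor. Then $X$ is not defective by the theorem of \cite{Bal24} recalled in the introduction.
\end{itemize}

\emph{Type (C), with $T$ a product of one or two linear factors.} We have $\dim Z\le n_0=o(n)$. Let $\p^{b-1}$ be the largest factor of $T$, and write $X=Y'\times\p^{b-1}$. Then $Y'$ is large and $\dim Y'\le b+o(b)$. So Proposition \ref{prop:linear} applies.

\emph{Type (C), with $T=\V^2_{b-1}$.} Here $n\sim b$, $N\sim N_0b^2/2$ and $N_0=O(b)$. Proposition \ref{prop:quadratic} gives $\delta(Y)=o(N_0b)$. Since $N_0\to\infty$, condition (1) of Theorem \ref{thm:product} holds.
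\end{proof}

\section{$Y\times\p^{b-1}$ is not defective}\label{sec:linear}

\begin{proposition}\label{prop:linear}
If $Y$ is a large sequence and $n/2\le b\le N-n+1$, then $Y\times\p^{b-1}$ is not defective.
\end{proposition}
\begin{proof}
We check the hypothesis of Theorem \ref{thm:elliptic}. Put $t=\rd{2N/(3n)}$. By Lemma \ref{lem:xi} below, on any large sequence there is a scheme $\xi$ which imposes independent conditions.

If $N/n^2\to\infty$, then $t+32(n+1)\le0.9N/(n+1)$. We conclude by Lemmas \ref{lem:rough}(2) and \ref{lem:stat}(2).

Otherwise we may assume \eqref{eq:thin}, and then $t\le2N_0/3$. Choose $J_0$ and $\xi_0$ on $Y_0$ by Lemma \ref{lem:xi}. Extend the coordinates to $Y$ by adding the affine coordinates of $\p^{a-1}$ at $e_1$ to the $w_\nu$. A section $\sum u_iF_i$ vanishes on $\xi$ if and only if $F_1\in J_0^2$ and $F_2,\dots,F_a\in J_0$. Distribute the $t$ double points evenly over $e_2,\dots,e_a$, so that each receives $O(1)$ of them.

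The conditions on $F_1$ are $\xi_0$ and $t$ general simple points. The conditions on any other $F_i$ are a subscheme of $\xi_0$ of length $32$, a bounded number of general double points, and at most $t$ general simple points. Without the simple points, they are independent by Lemmas \ref{lem:rough}(1) and \ref{lem:stat}(2). In both cases the total number of conditions is at most $2N_0/3+O(n_0)\le N_0$. So they are all independent.
\end{proof}

\begin{lemma}\label{lem:xi}
If $Y$ is a large sequence, then there are coordinates for which $\xi$ imposes independent conditions on $\LL_Y$.
\end{lemma}
\begin{proof}
Suppose that $Y$ has at least $40$ factors. Choose one affine coordinate in each of $40$ factors, and call them $x=x_1,\dots,x_{34}$ and $y=y_1,\dots,y_6$. Let the $w_\nu$ be the differences $x_i-x$ and $y_i-y$ for $i\ge2$, together with all the remaining affine coordinates. Products of distinct $x_i$ and $y_j$ give all $x^\alpha y^\beta$ with $\alpha\le31$ and $\beta\le3$, modulo $(w)$. Each $w_\nu$ involves at most two factors. Multiplying it by coordinates from the other factors gives all $w_\nu x^\alpha y^\beta$ with $\alpha\le15$ and $\beta\le1$, modulo $(w)^2$. These sections span $\OO_\xi$.

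Suppose that $Y$ has a factor of degree at least $3$ and dimension at least $31$. Label $31$ of its affine coordinates $z_{\alpha\beta}$, where $\alpha\le15$, $\beta\le1$ and $(\alpha,\beta)\ne(0,0)$. Put $x=z_{10}$ and $y=z_{01}$. Let the $w_\nu$ be the non-zero differences $z_{\alpha\beta}-x^\alpha y^\beta$, together with all the remaining affine coordinates. The ideal $J$ is generated by these remaining coordinates and by the quadrics $y^2$, $xz_{15,0}$ and $z_{\alpha+1,\beta}-xz_{\alpha\beta}$. Moreover, $1$ and the $z_{\alpha\beta}$ span $\OO/J$. Their products with the generators belong to $\LL_Y$ and span $J/J^2$.
\end{proof}

\section{$Y\times\V^2_{b-1}$ is almost non-defective}\label{sec:quadratic}

\begin{proposition}\label{prop:quadratic}
If $Y$ is a large sequence and $N=O(b)$, then $\delta(Y\times\V^2_{b-1})=o(Nb)$.
\end{proposition}

We specialize the points to subspaces, two coordinates at a time. This follows the strategy of \cite{BO}, in the form used for bidegree $(1,2)$ in \cite{AB09}.

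\begin{proof}
We first reduce to the case $n^2=o(b)$. This already holds if $N/n^2\to\infty$. In the situation \eqref{eq:thin}, we have $n_0^2=o(N_0a)=o(b)$, and the statement for $Y_0$ implies the one for $Y$ by Lemma \ref{lem:split}.

Write $\C^b=B_0\oplus B_1\oplus\dots\oplus B_h$, where $b_0=\dim B_0\in\{2n,2n+1\}$ and the other summands have dimension $2$. Put
\[
s=(b_0+1)N-\ru{N/2}(b_0+1+n)=\tfrac12N(b_0+1-n)+O(n).
\]
Take $s$ general points of $Y\times\p(B_0)$ and, for each $j\ge1$, take $N$ general points of $Y\times\p(B_0\oplus B_j)$. Their total number is $\frac12N(b+1-n)+O(n)$. The corresponding system of double points has virtual dimension $N\binom n2+O(nb)=o(Nb)$. So it is enough to show that it is regular.

Decompose a section as $F=\sum_{0\le j\le l\le h}F_{jl}$. Group the unknowns in the following order: first $F_{00}$, then the sums $F_{0j}+F_{jj}$, then the $F_{jl}$ with $1\le j<l$. The conditions are block triangular, with the diagonal blocks below. We show that each block has independent conditions. This is an open property, so we may use a different specialization for each block.

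\begin{itemize}
\item \emph{The block $F_{00}$.} The conditions are $s$ general double points of $Y\times\V^2_{b_0-1}$. The ratio of their number to the dimension of the system tends to $3/4$. So Lemma \ref{lem:rough}(2) applies.

\item \emph{The block $F_{0j}+F_{jj}$.} This section must be singular at the $N$ points of $Y\times\p(B_0\oplus B_j)$, and its derivatives along $B_j$ must vanish at the $s$ points. Let $x_1,x_2$ be coordinates on $B_j$. Write the section as $x_1G_1+x_2G_2+x_1x_2H$, where $H\in\LL_Y$ and $G_i$ is linear in $x_i$ and the coordinates of $B_0$.

Specialize $\ru{N/2}$ of the $N$ points to $x_2=0$ and the others to $x_1=0$. Their normal derivatives impose $N$ independent conditions on $H$. Each $G_i$ is a section on $Y\times\p^{b_0}$. It must be singular at $\rd{N/2}$ or $\ru{N/2}$ general points and vanish at $s$ general points of $x_i=0$. The double points are independent by Lemma \ref{lem:rough}(2), since the ratio again tends to $3/4$. They leave a space of dimension at least $s$.

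This space restricts injectively to $x_i=0$, because $\LL_Y(2^{\rd{N/2}})=0$. Indeed, the first double point imposes at least three conditions, and each further one imposes at least two or makes the system zero. So the $s$ simple points are independent as well.

\item \emph{The block $F_{jl}$.} The conditions are the derivatives along $B_l$ at the $j$-th group of points, and those along $B_j$ at the $l$-th group. They are independent by Lemma \ref{lem:twobytwo}.\qedhere
\end{itemize}
\end{proof}

\begin{lemma}\label{lem:twobytwo}
Let $\dim Y\ge2$, and let $F$ be a bilinear form on $\C^2\times\C^2$ with coefficients in $\LL_Y$. Suppose that $F(y_i)(u_i,\cdot)=0$ and $F(y_i')(\cdot,u_i')=0$ for general $y_i,y_i',u_i,u_i'$, where $1\le i\le N$. Then $F=0$. Equivalently, these $4N$ conditions are independent.
\end{lemma}
\begin{proof}
Two conditions of the same kind at the same point $y$ say that $F(y)=0$. This settles the case of even $N$.

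If $N$ is odd, pair off all but three conditions of each kind. The coefficients of $F$ then lie in the net $\LL_Y(1^{N-3})$, which maps $Y$ dominantly to $\p^2$. Choose a basis $z_1,z_2,z_3$ of the net dual to $y_1,y_2,y_3$. Then $F=\sum z_i\,\alpha_i\otimes\beta_i$, where $\alpha_i$ annihilates $u_i$. Scale the vectors so that $\sum\alpha_i=0$ and $\sum u_k'=0$.

The remaining conditions say that $\lambda_k=z_i(y_k')\beta_i(u_k')$ does not depend on $i$. Hence $\sum_k\lambda_k/z_i(y'_k)=0$ for $i=1,2,3$. The matrix $(1/z_i(y'_k))$ is invertible for general points. So all $\lambda_k$ vanish, and $F=0$.
\end{proof}

\end{document}
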